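\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{conjecture}{Conjecture}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\T{\mathbb T}\def\A{\mathbb A}\def\D{\mathbb D}
\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cU{\mathcal U}
\def\cX{\mathcal X}\def\sA{\mathfrak A}
\def\Leb{\mathrm{Leb}}\def\id{\mathrm{id}}\def\eps{\varepsilon}

\begin{document}
\title{Typical convex billiards have high emergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every table in a generic finite-parameter family of smooth strictly convex billiards has emergence of positive order: at arbitrarily small precisions, a stretched exponential number of measures is needed to describe the statistics of its trajectories. This establishes Berger's conjecture on high emergence for convex billiards.
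\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The billiard in a smooth oval is never ergodic, since the trajectories tangent to Lazutkin's caustics fill a set of positive measure \cite{La73}. These trajectories depend on a single invariant, so about $1/\eps$ measures describe their statistics with precision $\eps$. We show that, for a typical table, the other trajectories admit no description of polynomial size.

A \emph{table} is a bounded convex planar domain with $C^\infty$ boundary of positive curvature. We identify it with its support function, so the space of tables is
\[\cH=\{h\in C^\infty(\T):\ h+h''>0\},\qquad \T=\R/2\pi\Z .\]
The billiard map $f_h$ acts on $\A=\T\times[0,\pi]$. A point $(\psi,\delta)\in\A$ records the angle $\psi$ of the outer normal at the impact and the angle $\delta$ between the trajectory and the boundary. The map preserves the probability measure $\Leb_h$ proportional to $(h+h'')(\psi)\sin\delta\,d\psi\,d\delta$.

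For a compact manifold $\sA$, the smooth families $(h_a)_{a\in\sA}$ of tables form an open subset $\cH_\sA$ of $C^\infty(\sA\times\T)$. We call a property \textbf{\emph{Kolmogorov typical}}, in the strong sense of \cite{BT25}, if each space $\cH_\sA$ contains a residual set of families \emph{all} of whose members have the property. When $\sA$ is a point, this is genericity in $\cH$.

\subsection{The complexity of a typical table}
The \textbf{\emph{emergence}} $\cE_h(\eps)$ is the least number of probability measures which approximate the empirical measures of the orbits with mean error less than $\eps$; see Section \ref{s:def}. It is \emph{high} if it is not bounded by any power of $1/\eps$ as $\eps\to0$.

\begin{conjecture}[Berger \cite{Be17,Be26}]
In many classes of differentiable systems, a typical system has high emergence.
\end{conjecture}

The conjecture is a separate question for each class. For billiards, to our knowledge, not even one table with high emergence was known. We prove the conjecture on the whole space $\cH$, with a stretched exponential bound.

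\begin{theo}\label{A}
There is an absolute constant $\kappa>0$ such that a Kolmogorov typical table $h\in\cH$ satisfies
\[\limsup_{\eps\to0}\frac{\log\log\cE_h(\eps)}{|\log\eps|}\ge\kappa .\]
\end{theo}

The proof distinguishes trajectories using only the distribution of their impact points on the boundary. It rests on the construction of polynomially large sets which are periodic up to a stretched exponentially small error. These sets are typical as well.

\begin{theo}\label{B}
For a Kolmogorov typical table $h\in\cH$, there are infinitely many positive integers $M$ such that
\begin{equation}\label{e:B}
\Leb_h\bigl\{x\in\A:\ d(f_h^M(x),x)<\exp(-M^{1/6})\bigr\}>M^{-2}.
\end{equation}
\end{theo}

\subsection{Reduction to a local statement}
For $j\ge1$, let $\cO_j$ be the interior of the set of tables with $\cE_h(\eps)>\exp(\eps^{-\kappa})$ for some $\eps<1/j$. Let $\cO'_j$ be the interior of the set of tables which satisfy \eqref{e:B} for some $M>j$.

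\begin{theo}[Main]\label{C}
For a suitable absolute constant $\kappa>0$, every table has an open neighborhood $\cU\subset\cH$ with the following property. Let $\cO$ be one of the sets $\cO_j$, $\cO'_j$, and let $K$ be a closed cube of any dimension. Then every smooth family $(h_a)_{a\in K}$ in $\cU$ is a $C^\infty$ limit of smooth families in $\cO$.
\end{theo}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
The families with values in $\cO$ form an open subset of $\cH_\sA$. By Baire's theorem, it is enough to show that this subset is dense.

Given a family, cover $\sA$ by finitely many compact sets $K_i'$, each in the interior (relative to $\sA$) of a coordinate cube $K_i$ on which the family takes values in a neighborhood $\cU_i$ from Theorem \ref{C}. Apply the theorem on $K_1$, and multiply the perturbation by a fixed function of $a$ supported in $K_1$ and equal to $1$ on $K'_1$. The new family lies in $\cO$ over $K_1'$. This condition is open, and so is that of lying in $\cU_i$ over $K_i$. Hence we can treat $K_2,K_3,\dots$ in turn, by ever smaller perturbations.
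\end{proof}

We prove Theorem \ref{C} for $\cO'_j$ in Section \ref{s:disc}, and for $\cO_j$ in Section \ref{s:em}. After an analytic approximation, the table is modified twice, on a single short arc. The first modification creates, next to a KAM curve, a disc on which an iterate of the billiard map is extremely close to the identity. The second one divides part of this disc into $2^n$ strips, and encodes a different binary word of length $n$ in the statistics of each strip.

\subsection{State of the art}\

\medskip
\paragraph{\bf Emergence}
The notion is due to Berger \cite{Be17}. Berger and Bochi \cite{BB21} proved that a generic area-preserving surface diffeomorphism with an elliptic point has emergence of maximal order. Berger and Turaev \cite{BT25} extended this to all members of generic families of symplectomorphisms with a non-degenerate elliptic point, in any dimension. In constrained classes, examples are known among H\'enon maps \cite{BB23} and flows with all orbits closed \cite{Co26}; see the survey \cite{Be26} for others.

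We use two techniques from this literature. Storing many statistics in thin annuli protected by KAM theory comes from \cite{BB21}. Following a KAM curve of constant rotation number through a family, and then passing to a nearby rational number, comes from Asaoka \cite{As17} and from \cite{BT25}.

\medskip
\paragraph{\bf Open sets of periodic points}
The genericity theorems of \cite{BB21,BT25} first create an open set of periodic points, and then perform an arbitrary local symplectic perturbation in it. Neither step is available for billiards. The first would contradict Ivrii's conjecture that periodic trajectories have measure zero \cite{Iv80}; see the recent preprint \cite{P1} on the planar case. The second is ruled out because a perturbation of the table is a function of one variable, which acts on all trajectories hitting a given arc. Theorem \ref{B} limits the quantitative forms that Ivrii's conjecture can take for generic tables.

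\medskip
\paragraph{\bf Degenerate periodic trajectories}
Callis \cite{Ca22} proved that, for every $n$, a dense set of tables has a periodic orbit whose return map agrees with the identity to order $n$. Our argument needs the order to grow like a power of the period, with bounds on the domain and on the dependence on parameters. To obtain this, we cancel the resonant terms of a normal form with the Taylor coefficients of the boundary. This idea is due to Treschev \cite{Tr13}, who used it to construct formally linearizable orbits of period two; Gevrey bounds for his series are in \cite{WZ22}. Other density results for convex tables concern rational caustics \cite{KZ18} and positive metric entropy \cite{P2}.

\medskip
Our constant $\kappa$ is small, while the general upper bound for the order of emergence on a surface is $2$ \cite{BB21}. We leave open the following.

\begin{problem}
What is the order of emergence of a generic convex billiard?
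\end{problem}

\section{Billiard maps and KAM curves}
We work with oriented lines, in the coordinates used by Bialy and Mironov \cite{BM17}. The pair $(\varphi,p)$ denotes the line $x_1\cos\varphi+x_2\sin\varphi=p$, directed by $(-\sin\varphi,\cos\varphi)$. We put $\omega=d\varphi\wedge dp$. The Hamiltonian field of a function $W$ is $\cX_W=(-\partial_pW,\partial_\varphi W)$, that is, $\iota_{\cX_W}\omega=-dW$.

The incoming and outgoing lines at $(\psi,\delta)$ are
\begin{align*}
I_h(\psi,\delta)&=\bigl(\psi-\delta,\ h(\psi)\cos\delta-h'(\psi)\sin\delta\bigr),\\
O_h(\psi,\delta)&=\bigl(\psi+\delta,\ h(\psi)\cos\delta+h'(\psi)\sin\delta\bigr).
\end{align*}
Both maps are diffeomorphisms from the interior of $\A$ onto the set of lines meeting the interior of the table, and both pull $\omega$ back to $-(h+h'')\sin\delta\,d\psi\wedge d\delta$. Thus $I_h$ conjugates $f_h=I_h^{-1}\circ O_h$ to the exact symplectic twist map $T_h=O_h\circ I_h^{-1}$. For a line $\zeta=I_h(\psi,\delta)$, we write
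\[\Psi_h(\zeta)=\psi,\qquad w_h(\zeta)=2\sin\delta .\]
We call $\Psi_h(T_h^j\zeta)$ the \emph{$j$-th impact} of $\zeta$.

Let us compute the effect of replacing $h$ by $h+u$, with $u$ small, away from the lines tangent to the table. For $\zeta=I_h(\psi,\delta)$, set
\begin{align*}
A_-(\zeta)&=\zeta+\bigl(0,\ u(\psi)\cos\delta-u'(\psi)\sin\delta\bigr),\\
A_+(\zeta)&=T_h^{-1}\bigl(T_h\zeta+(0,\ u(\psi)\cos\delta+u'(\psi)\sin\delta)\bigr),
\end{align*}
and $S_u=A_+\circ A_-^{-1}$.

\begin{lemma}\label{l:kick}
We have $T_{h+u}=T_h\circ S_u$, $\Psi_{h+u}=\Psi_h\circ A_-^{-1}$ and $w_{h+u}=w_h\circ A_-^{-1}$. The part of $A_+-A_-$ which is linear in $(u,u')$ is $\cX_W$, where $W=w_h\cdot(u\circ\Psi_h)$.
\end{lemma}
\begin{proof}
The identities follow from $I_{h+u}=A_-\circ I_h$ and $O_{h+u}=T_h\circ A_+\circ I_h$. As $T_h$ preserves $\omega$, the contraction of $\omega$ with the linear part of $A_+-A_-$ is
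\[-(u\cos\delta+u'\sin\delta)\,d(\psi+\delta)+(u\cos\delta-u'\sin\delta)\,d(\psi-\delta)=-d(2u\sin\delta).\qedhere\]
\end{proof}

In particular, $S_u$ fixes the lines whose impact is outside the support of $u$. For any $k$, Taylor's formula gives
\begin{equation}\label{e:kick}
\|S_u-\id-\cX_W\|_{C^k}\le C\|u\|_{C^{k+2}}^2 ,
\end{equation}
where $C$ depends only on $k$, on $\|h\|_{C^{k+4}}$, and on positive lower bounds for $h+h''$ and $\sin\delta$.

A \textbf{\emph{KAM curve}} of rotation number $\alpha$ is a $C^\infty$ embedding $\theta\mapsto(\varphi(\theta),p(\theta))$ of $\R/\Z$ which conjugates $\theta\mapsto\theta+\alpha$ to $T_h$, where $\alpha$ is Diophantine and $\varphi$ is an increasing diffeomorphism onto $\T$. Along such a curve, the impact is $\frac12(\varphi(\theta)+\varphi(\theta+\alpha))$ for suitable lifts, so it is also a diffeomorphism $\R/\Z\to\T$. Since the curve is a graph and $T_h$ is a twist map, its torsion is nonzero. We use three known results.

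\begin{theorem}[Existence \cite{La73,Do82} and persistence \cite{Mo62,Bo86}]\label{t:KAM}
For every table there are a Diophantine number $\alpha$ and an open neighborhood $\cU\subset\cH$ such that each $h\in\cU$ has a KAM curve of rotation number $\alpha$. Along a smooth family in $\cU$, this curve depends smoothly on the parameter.
\end{theorem}

This will be the neighborhood in Theorem \ref{C}.

\begin{proposition}[Birkhoff normal form with parameters, {\cite[\S2]{BT25}}]\label{p:BNF}
Let $(h_a)_{a\in K}$ be a smooth family in $\cU$ and let $D\ge2$. There are symplectic parametrizations $\Gamma_a(\theta,y)$ of neighborhoods of the KAM curves $\{y=0\}$, smooth in $(a,\theta,y)$, such that
\[\Gamma_a^{-1}\circ T_{h_a}\circ\Gamma_a(\theta,y)=(\theta+\alpha+\beta_a(y),\,y)+O(y^D).\]
Here $\beta_a$ is a polynomial with coefficients smooth in $a$, with $\beta_a(0)=0$ and $\beta_a'(0)\ne0$.
\end{proposition}

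\begin{theorem}[Moser's small twist theorem \cite{Mo62}; see also \cite{Or01}]\label{t:twist}
There are an integer $k$ and $\eps_0>0$ with the following property. Consider a smooth embedding of $\T\times[1,2]$ into $\T\times\R$ of the form
\[(\Theta,\rho)\mapsto\bigl(\Theta+\Theta_0+\gamma(\rho+f_1(\Theta,\rho)),\ \rho+\gamma f_2(\Theta,\rho)\bigr),\]
where $\Theta_0\in\R$, $0<\gamma\le1$ and $\|f_1\|_{C^k}+\|f_2\|_{C^k}<\eps_0$. If every essential simple closed curve meets its image, then some essential simple closed curve is invariant.
\end{theorem}

We fix such an integer $k$ for the rest of the paper, taking $k\ge7$.

\section{Almost periodic discs}\label{s:disc}
Let $(h_a)_{a\in K}$ be a smooth family in $\cU$, and fix $r\ge k+4$. To prove Theorem \ref{C}, it suffices to find perturbations which are arbitrarily small in $C^r(K\times\T)$. By truncating Fourier series, we may assume that the $h_a$ are trigonometric polynomials of bounded degree.

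Let $q'/q$ run through the convergents of $\alpha$, so that $|q\alpha-q'|<1/q$. Put
\[s=q^r,\qquad \tau=2\pi/s,\qquad \lambda=e^{-i\tau},\qquad N=\lfloor s^{1/5}\rfloor .\]
All limits are taken as $q\to\infty$. Implicit constants may depend on the family, on $r$ and on the number of derivatives, but not on $q$ or $a$. We write $z=X+iY$ and $\D=\{|z|\le1/4\}$. For functions of $(a,z)\in K\times\D$, ``bounded'' and ``converges'' refer to all derivatives of order at most $r$ in $a$ and of any order in $z$. We often omit the index $a$.

\begin{proposition}\label{p:disc}
For large $q$ there are smooth families of tables $h_a^*$, and of embeddings $E_a$ of $\{|z|\le1/3\}$ into the space of lines, such that $h^*-h\to0$ in $C^r(K\times\T)$ and:
\begin{enumerate}[\rm(i)]
\item $E^{-1}\circ T_{h^*}^q\circ E(z)=\lambda z+O(e^{-N})$ on $\D$, with all derivatives in $z$.
\item On $\D$ we have
\[\Psi_{h^*}\circ E=\psi_a+c_aq^{-2}\,\Xi,\qquad E^*\omega=c'_a\tau q^{-5}J\,dX\wedge dY,\]
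where $\Xi$ converges to $X$ and $J$ converges to $1$. Here $c_a>0$, and the functions $\psi_a$, $c_a^{\pm1}$, $(c_a')^{\pm1}$ and $(w_{h^*}\circ E)^{\pm1}$ are bounded.
\item For $0<j<q$, the $j$-th impact of any line of $E(\D)$ on the table $h^*$ is at distance at least $\mathrm{const}/q$ from $\psi_a$.
\item $E$ is bounded, its image approaches the KAM curve of $h_a$, and each derivative of $E_a^{-1}$ is $s^{O(1)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We compute in a Banach algebra, which takes care of the derivatives in $a$. Let $\cR=C^r(K,\C)$, with the submultiplicative norm $\sum_{|j|\le r}\sup|\partial^jc|/j!$. Let $\cB$ be the algebra of series
\[\textstyle\sum_{j,l\ge0}c_{jl}z^j\bar z^l,\qquad c_{jl}\in\cR,\quad\text{with finite norm }\sum\|c_{jl}\|_\cR .\]
The elements $X$ and $Y$ have norm $1$. A bound in $\cB$ implies a bound, in the sense above, on every disc of radius less than $1$.

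By an \emph{analytic germ} we mean a real-analytic germ at the origin which extends holomorphically to a fixed complex ball, where it depends smoothly on $a$ (and on $\theta$, when present). By Cauchy's estimates, its Taylor coefficients of order $j$ have norm at most $C^{j+1}$ in $\cR$. So small elements of $\cB$ can be substituted for its variables. If the germ vanishes to order $j$, the norm of the result is at most a constant times the $j$-th power of the norm of the arguments.

\medskip
\noindent\textbf{First step: The unperturbed return map is a small shear.}
Apply Proposition \ref{p:BNF} with $D=3r+4$. Since $\varphi'(\theta)>0$, the germ $(x,y)\mapsto\Gamma(\theta+x,y)$ has a generating function $\Sigma(\varphi,y)$, with $p=\partial_\varphi\Sigma$ and $x=\partial_y\Sigma$. Replace $\Sigma$ by its Taylor polynomial of degree $D$ at $(\varphi(\theta),0)$. This gives a symplectic analytic germ $\Lambda_\theta(x,y)=\Gamma(\theta+x,y)+O(|(x,y)|^D)$. Therefore
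\begin{align}
\Lambda_{\theta+\alpha}^{-1}\circ T_h\circ\Lambda_\theta(x,y)&=(x+\beta(y),y)+O(|(x,y)|^D),\label{e:step}\\
\Lambda_0^{-1}\circ\Lambda_\theta(x,y)&=(x+\theta,y)+O\bigl((|\theta|+|(x,y)|)^D\bigr)\quad\text{for small }\theta.\label{e:close}
\end{align}
As $h$ is a trigonometric polynomial, the left-hand sides are analytic germs. In \eqref{e:close}, the Taylor coefficients of order $j<D$ of the remainder are $O(|\theta|^{D-j})$ in $\cR$. Hence both estimates hold for $x,y\in\cB$.

Define $y_*\in\cR$ as the small solution of $\beta(y_*)=q'/q-\alpha$, so that $\|y_*\|=O(q^{-2})$. Put
\[\ell=q^{-2},\qquad \ell'=\frac{\tau\ell}{q\,\beta'(y_*)},\qquad E_0(X,Y)=\Lambda_0(\ell X,\ y_*+\ell'Y).\]
We claim that, for $\tilde X,\tilde Y\in\cB$ of norm at most $2$,
\begin{equation}\label{e:shear}
E_0^{-1}\circ T_h^q\circ E_0(\tilde X,\tilde Y)=(\tilde X+\tau\tilde Y,\ \tilde Y)+O(\tau^2).
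\end{equation}
Let $(x_j,y_j)$ be the coordinates of the $j$-th iterate in the chart $\Lambda_{j\alpha}$. By \eqref{e:step} and induction on $j\le q$,
\[y_j=y_0+O(jq^{-D}),\qquad x_j=x_0+j\beta(y_0)+O(j^2q^{-D}),\]
and in particular $(x_j,y_j)=O(1/q)$. By \eqref{e:close} with $\theta=q\alpha-q'$, the $q$-th iterate has the following coordinates in the chart $\Lambda_0$:
\[x_0+q\bigl(\beta(y_0)-\beta(y_*)\bigr)+O(q^{2-D}),\qquad y_0+O(q^{1-D}).\]
Now $q(\beta(y_0)-\beta(y_*))=\ell(\tau\tilde Y+O(\tau^2))$ and $q^{4-D}=O(\tau^3)$. Rescaling gives \eqref{e:shear}.

Let $\psi_a=\Psi_h(E_0(0,0))$. The same computation shows that the $j$-th iterate of a real point $E_0(X,Y)$, with $|X|,|Y|\le2$, is $O(q^{-2})$-close to $\Gamma(jq'/q,0)$. Consequently,
\begin{equation}\label{e:far}
\text{its $j$-th impact is at distance }\ge\mathrm{const}/q\text{ from $\psi_a$, for }0<j<q .
\end{equation}

\medskip
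\noindent\textbf{Second step: Turning the shear into a rotation.}
Let $\xi$ be the local inverse of $x\mapsto\Psi_h(\Lambda_0(x,y_*))$, and let $\bar w(x)=w_h(\Lambda_0(x,y_*))$. Let $g$ be a polynomial of degree at most $N$ with coefficients in $\cR$. We write $\|g\|$ for the sum of the norms of its coefficients, and assume $\|g\|\le1/N$. Set $V(X)=X^2/2+\int_0^Xg$ and
\begin{equation}\label{e:u}
u(\psi)=-\tau\ell\ell'\,\frac{(\chi V)(\xi(\psi)/\ell)}{\bar w(\xi(\psi))},
\end{equation}
where $\chi$ is a fixed cut-off function, supported in $[-\frac34,\frac34]$ and equal to $1$ on $[-\frac12,\frac12]$. By Cauchy's estimates, $\|u\|_{C^r(K\times\T)}=O(\tau^2q^{2r-5})$, which tends to $0$.

We first compute $S_u$ in the chart $E_0$ with the factor $\chi$ omitted. In this chart,
\begin{equation}\label{e:xi}
\ell^{-1}\xi\circ\Psi_h=X+O(\tau),\qquad w_h/(\bar w\circ\xi\circ\Psi_h)=1+O(\tau),
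\end{equation}
because both remainders vanish for $Y=0$ and $\ell'/\ell=O(\tau)$. These estimates hold with derivatives, for arguments of norm at most $2$ in $\cB$. Moreover, $V$, $V'$ and $V''$ are $O(1)$ on the ball of radius $1+3/N$ of $\cB$, since $N\|g\|\le1$.

It follows that $u\circ\Psi_h$, $u'\circ\Psi_h$ and their first derivatives in $(X,Y)$ are $O(\tau\|\ell'\|)$ for arguments of norm at most $1+2/N$. In the chart $\Lambda_0$, the maps $A_\pm$ are analytic germs in $(x,y,u,u')$, equal to the identity when $u=u'=0$. So, in the chart $E_0$, the maps $A_\pm-\id$ and their first derivatives are $O(\tau)$, and their terms of order at least two in $(u,u')$ are $O(\tau^2)$. As $\tau=o(1/N)$, the contraction principle defines $A_-^{-1}=\id+O(\tau)$ for arguments of norm at most $1+1/N$. Lemma \ref{l:kick} then gives $S_u=\id+\cX_W+O(\tau^2)$.

Since $E_0^*\omega=\ell\ell'\,dX\wedge dY$, formulas \eqref{e:u} and \eqref{e:xi} give $\cX_W=(0,-\tau V'(X))+O(\tau^2)$. Combining this with \eqref{e:shear}, we find that $F_g=E_0^{-1}\circ T_h^q\circ S_u\circ E_0$ satisfies
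\begin{equation}\label{e:F}
F_g(\tilde X,\tilde Y)=\bigl(\tilde X+\tau\tilde Y,\ \tilde Y-\tau\tilde X-\tau g(\tilde X)\bigr)+O(\tau^2)
\end{equation}
for $\|\tilde X\|,\|\tilde Y\|\le1+1/N$ and $\|g\|\le1/N$. The remainder is holomorphic in $(\tilde X,\tilde Y,g)$.

Suppose now that $g$ is real, and restore the factor $\chi$. For a real point with $|X+iY|\le2/5$, the impact of index $0$ falls where $\chi=1$. By \eqref{e:far}, the next $q-1$ impacts miss the support of $u$, which lies within $O(q^{-2})$ of $\psi_a$. So on this disc $F_g$ is the true return map $E_0^{-1}\circ T_{h+u}^q\circ E_0$. In particular, it preserves area.

\medskip
\noindent\textbf{Third step: Linearization to order $N$.}
We regard $F_g$ as a map of the complex variable $z$. Call the monomials $z|z|^{2j}$ \emph{resonant}. We look for three polynomials with coefficients in $\cR$:
\begin{itemize}
\item $Z(z,\bar z)$, of degree at most $N$, with no resonant monomial;
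\item $g$, real and odd, of degree at most $N$;
\item $b$, real, such that $zb(|z|^2)$ has degree at most $N$.
\end{itemize}
We require $P(z)=z+Z$ to satisfy
\begin{equation}\label{e:conj}
F_g(P(z))=P(\lambda z)+\tau\lambda z\,b(|z|^2)\quad\text{modulo terms of degree}>N .
\end{equation}

As $\lambda=1-i\tau+O(\tau^2)$, formula \eqref{e:F} reads
\[F_g(z+Z)=\lambda\bigl(z+Z-i\tau g(X)+\tau\,\mathcal N(Z,g)\bigr),\]
where
\[\mathcal N(Z,g)=-i\bigl(g(X+\mathrm{Re}\,Z)-g(X)\bigr)+O(\tau).\]
Consider the ball $\|Z\|,\|g\|\le N^{-3}$. There, the first term of $\mathcal N$ is $O(N^{-5})$ and has Lipschitz constant $O(N^{-2})$. The second term is $O(\tau)=O(N^{-5})$, and its Lipschitz constant is $O(N\tau)$ by Cauchy's estimates. So $\mathcal N=O(N^{-5})$, with Lipschitz constant $O(N^{-2})$.

Equation \eqref{e:conj} says that the truncation of $\mathcal N(Z,g)$ at degree $N$ equals
\[\mathcal L(Z,g,b):=\tau^{-1}\bigl(\lambda^{-1}Z(\lambda z)-Z(z)\bigr)+ig(X)+zb(|z|^2).\]
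We check that the real-linear operator $\mathcal L$ is an isomorphism onto the polynomials of degree at most $N$, with $\|\mathcal L^{-1}\|=O(N)$. The coefficient of $z|z|^{2j}$ in $\mathcal L(Z,g,b)$ is
\[b_j+i\,2^{-2j-1}\tbinom{2j+1}{j}\,g_{2j+1},\qquad\text{and}\quad 2^{-2j-1}\tbinom{2j+1}{j}\ge\tfrac1{2j+2}.\]
So the resonant coefficients determine $b$ and $g$, at the cost of a factor at most $N+1$. A non-resonant monomial $z^j\bar z^l$ of $Z$ is multiplied by $\tau^{-1}(\lambda^{j-l-1}-1)$. This number has modulus at least $2/\pi$, because $0<|j-l-1|\le N+1\le s/2$. So the other coefficients determine $Z$, with the required bound.

The contraction principle now gives a solution of \eqref{e:conj} with $Z,g,b=O(N^{-4})$. For each fixed $a$, the same estimates give a contraction in finite dimension, depending smoothly on $a$. By the implicit function theorem, the solution is $C^\infty$ in $a$.

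We show next that $b=0$. Fix $a$, let $\rho>0$ be small, and consider the closed curves
\[\vartheta\mapsto P(\lambda\rho e^{i\vartheta})\qquad\text{and}\qquad\vartheta\mapsto F_g(P(\rho e^{i\vartheta})).\]
They enclose the same area, since $F_g$ preserves area. The area enclosed by a curve $\sum_m c_me^{im\vartheta}$ is $\pi\sum_m m|c_m|^2$. For the first curve, $c_1=\lambda\rho$, because $Z$ has no resonant monomial. By \eqref{e:conj}, up to an error $O(\rho^{N+1})$ in $C^1$, the second curve is obtained from the first by multiplying $c_1$ by $1+\tau b(\rho^2)$. Both curves have length $O(\rho)$, so
\[\rho^2\bigl((1+\tau b(\rho^2))^2-1\bigr)=O(\rho^{N+2})\qquad\text{as }\rho\to0 .\]
Thus $b(\rho^2)=O(\rho^N)$. Its degree in $\rho$ is less than $N$, so $b=0$.

\medskip
\noindent\textbf{Conclusion.}
Take $h^*=h+u$ for this $g$, and $E=E_0\circ P$. The series $F_g(P(z))-P(\lambda z)$ is bounded in $\cB$ and has no term of degree at most $N$. Hence it is $O(e^{-N})$ on $\D$, with all its derivatives. Since $P-z\to0$ in $\cB$, this proves (i). Item (iv) follows from the definition of $E_0$, and (iii) from \eqref{e:far}.

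For (ii), take $c_a=(\xi^{-1})'(0)$, $c_a'=1/\beta'(y_*)$ and $J=\det DP$. By Lemma \ref{l:kick} and \eqref{e:xi}, we have $\Psi_{h^*}\circ E=\xi^{-1}\bigl(\ell(\mathrm{Re}\,P+O(\tau))\bigr)$. So $\Xi=\mathrm{Re}\,P+O(\tau+\ell)$, the remainder being measured in $\cB$. Finally, $w_{h^*}\circ E=w_h\circ A_-^{-1}\circ E$ is bounded, and so is its reciprocal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C} for $\cO_j'$]
Put $M=sq$. Since $\lambda^s=1$, item (i) gives
\begin{equation}\label{e:id}
E^{-1}\circ T_{h^*}^{M}\circ E=\id+O(se^{-N})\quad\text{on }\{|z|\le1/5\},\text{ with all derivatives in $z$.}
\end{equation}
So $f_{h^*}^M$ moves the points of the compact set $I_{h^*}^{-1}\circ E(\{|z|\le1/5\})$ by $O(se^{-N})$. This is $o(\exp(-M^{1/6}))$, because $r\ge11$ gives $M^{1/6}\le s^{2/11}=o(N)$. By (ii), the measure of this set is at least $\mathrm{const}/(Mq^4)$, which exceeds $M^{-2}$ for large $q$. These strict inequalities persist for nearby tables. Hence $h_a^*\in\cO_j'$ for all $a\in K$ when $q$ is large.
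\end{proof}

\section{Emergence}\label{s:em}
\subsection{Definition of the emergence}\label{s:def}
By Birkhoff's theorem, the empirical measure
\[\mathsf e(x)=\lim_{m\to\infty}\frac1m\sum_{j<m}\delta_{f_h^j(x)}\]
exists for almost every $x\in\A$. The Kantorovich--Wasserstein distance $\mathsf d(\mu,\mu')$ between probability measures on $\A$ is the supremum of $\int\phi\,d(\mu-\mu')$ over the $1$-Lipschitz functions $\phi$.

\begin{definition}[\cite{Be17,BB21}]
The emergence $\cE_h(\eps)$ is the least cardinality of a set $\mathcal F$ of probability measures on $\A$ such that $\int\mathsf d(\mathsf e(x),\mathcal F)\,d\Leb_h(x)<\eps$.
\end{definition}

\begin{lemma}\label{l:count}
Suppose that $\A$ contains $2^n$ disjoint sets, each of measure at least $2^{-n}m$, such that points of different sets have empirical measures at distance at least $\varsigma$. Then $\cE_h(\eps)>2^{n-1}$ for all $\eps\le m\varsigma/4$.
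\end{lemma}
\begin{proof}
A given measure is at distance less than $\varsigma/2$ from empirical measures of at most one of the sets. If $\#\mathcal F\le2^{n-1}$, the integrand is therefore at least $\varsigma/2$ on at least half of the sets.
\end{proof}

\subsection{Proof of Theorem \ref{C} for $\cO_j$}
We start from the family $h^*$ of Proposition \ref{p:disc}, and write $T,\Psi,w$ for $T_{h^*},\Psi_{h^*},w_{h^*}$. Put
\[M=sq,\qquad n=\lfloor s^{1/(k+3)}\rfloor .\]
Then $n\le s^{1/10}=o(N)$, so any fixed power of $2^ns$ is $e^{o(N)}$.

\medskip
\noindent\textbf{First step: Two impacts as coordinates.}
The function $\vartheta\mapsto\Xi(e^{i\vartheta}/8)$ converges to $\frac18\cos\vartheta$. So it has a unique maximum point $\vartheta_a$, which is non-degenerate, smooth in $a$ and bounded in $C^r(K)$. Set
\[z_j=\tfrac18\lambda^je^{i(\vartheta_a+\tau/3)},\qquad 0\le j<s .\]
The arguments of $z_0$ and $z_1$ are at distances $\tau/3$ and $2\tau/3$ from $\vartheta_a$, and all the others are at distance at least $4\tau/3$. Therefore each of $\Xi(z_0)$ and $\Xi(z_1)$ differs from all the other values $\Xi(z_j)$ by at least $\mathrm{const}\cdot s^{-2}$.

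For $j=0,1$, let $\psi^j=\Psi(E(z_j))$ and $w_j=w(E(z_j))$. Let $\nu=c_aq^{-2}s^{-6}$, and define
\[x=\frac{\Psi(E(z))-\psi^0}{\nu},\qquad y=\frac{\Psi(E(\lambda z))-\psi^1}{\nu}.\]
The map $z\mapsto\bigl(\Xi(z),(\Xi(\lambda z)-\Xi(z))/\tau\bigr)$ converges to the identity. It differs from its value at $z_0$ by $s^{-6}\bigl(x,(y-x)/\tau\bigr)$. Hence $(x,y)\in[-3,3]^2$ are coordinates on a set of lines $Q$ around $E(z_0)$. On $Q$ we have, with all derivatives in $(x,y)$,
\begin{equation}\label{e:Q}
\begin{gathered}
z=z_0+O(s^{-5}),\qquad \omega=\omega_0\,(1+O(s^{-5}))\,dx\wedge dy,\\
w(E(\lambda^jz))=w_j\,(1+O(s^{-5}))\quad\text{for } j=0,1 .
\end{gathered}
\end{equation}
Here $|\omega_0|$ is comparable to $q^{-5}s^{-12}$, so $|\omega_0|\ge s^{-13}$. As functions of $a$, the quantities $\psi^j$, $w_j^{-1}$, $\nu^{-1}$ and $\omega_0$ have $C^r$ norms $s^{O(1)}$.

Consider the disjoint arcs $J_j=[\psi^j-4\nu,\psi^j+4\nu]$, $j=0,1$. From (i), (iii), \eqref{e:Q} and the separation of the values $\Xi(z_j)$, we obtain:
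\begin{itemize}
\item[$(\ast)$] Among the impacts of index $0,\dots,M-1$ of a line of $Q$, only that of index $0$ lies in $J_0$, and only that of index $q$ lies in $J_1$.
\end{itemize}
All these impacts stay at distance at least $s^{-O(1)}$ from the endpoints of the two arcs.

\medskip
\noindent\textbf{Second step: An oscillator for each binary word.}
Fix a smooth function $B$ with compact support in $(0,1)$, such that $\int B=0$ and $\int B^2=1$. The functions $B_i(\vartheta)=B(2n\vartheta-i)$, for $n\le i<2n$, have disjoint supports in $(\frac12,1)$. For a word $\sigma=(\sigma_i)\in\{0,1\}^n$, put
\[\varrho_\sigma(\eta)=1+\eta^2+s^{-1}\sum_i\sigma_iB_i(\arccos\eta),\]
where the sum is extended by zero to $\R$. Since $n^{k+2}=o(s)$, the last term tends to $0$ in $C^{k+2}$, uniformly in $\sigma$. Let $\eta_\sigma$ be the inverse of the map $\eta\mapsto\int_0^\eta\varrho_\sigma$, and define
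\[H_\sigma(x,\hat y)=x^2+\eta_\sigma(\hat y)^2\qquad\text{on }[-2,2]\times[-5,5].\]

For $R$ near $1$, write $x=R\sin\vartheta$ and $\eta_\sigma(\hat y)=R\cos\vartheta$. The Hamiltonian flow of $H_\sigma$ for the form $dx\wedge d\hat y$ is $\dot R=0$, $\dot\vartheta=-2/\varrho_\sigma(R\cos\vartheta)$. Introduce the angle
\[\Theta=\frac{2\pi}{\Pi_\sigma(R)}\int_0^\vartheta\varrho_\sigma(R\cos\vartheta')\,d\vartheta',\qquad\text{where }\Pi_\sigma(R)=\int_0^{2\pi}\varrho_\sigma(R\cos\vartheta)\,d\vartheta .\]
The flow becomes $\dot R=0$, $\dot\Theta=\Omega_\sigma(R):=-4\pi/\Pi_\sigma(R)$. The change of coordinates $(x,\hat y)\mapsto(\Theta,R)$ and its inverse are uniformly bounded in $C^{k+2}$. We have $\Pi_\sigma(1)=3\pi$, and $\Pi_\sigma(R)\to2\pi+\pi R^2$ in $C^{k+2}$. Hence $\Omega_\sigma(1)=-4/3$ and $\Omega_\sigma'(1)\to8/9$.

The word can be read from the distribution of $x$. Let $\phi_i(x)=B_i(\arcsin x)$, extended by zero. This function is bounded and has Lipschitz constant $O(n)$. Its time average on the orbit $R=1$ is
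\begin{equation}\label{e:avg}
m_i(\sigma)=\frac1{3\pi}\int_0^{2\pi}\phi_i(\sin\vartheta)\,\varrho_\sigma(\cos\vartheta)\,d\vartheta=m_i(0)+\frac{\sigma_i}{6\pi ns}.
\end{equation}
Indeed, the part of the integrand which depends on $\sigma$ vanishes unless $\sin\vartheta>0$ and $\cos\vartheta>0$, and there it equals $s^{-1}\sigma_iB_i(\vartheta)^2$.

\medskip
\noindent\textbf{Third step: Realizing all the oscillators in one table.}
Choose points $y_\sigma\in[0,1]$, one for each word, at mutual distances at least $2^{-n}$. Let $\Delta=2^{-n-4}$. Using fixed cut-off functions, construct $v_0$ and $v_1$, supported in $(-3,3)$, such that
\[v_0(x)=x^2\ \text{ for }|x|\le2,\qquad v_1(y_\sigma+\Delta\hat y)=\eta_\sigma(\hat y)^2\ \text{ for }|\hat y|\le5\text{ and all }\sigma,\]
and such that their derivatives of any fixed order are $e^{o(N)}$. Put $t=e^{-N/2}$ and
\[u^\sharp(\psi)=t\,\omega_0\Delta\sum_{j=0,1}\frac1{w_j}\,v_j\Bigl(\frac{\psi-\psi^j}{\nu}\Bigr),\qquad h^\sharp=h^*+u^\sharp .\]
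Then $\|u^\sharp\|_{C^r(K\times\T)}\le e^{-N/2+o(N)}$, so $h^\sharp\to h$ in $C^r(K\times\T)$.

Let $S=T^{-1}\circ T_{h^\sharp}$ and $W=w\cdot(u^\sharp\circ\Psi)$. The map $S$ moves points by at most $e^{-N/2+o(N)}$, also in the coordinate $z$, and $\Psi_{h^\sharp}-\Psi$ obeys the same bound. Hence $(\ast)$ holds for $h^\sharp$ too. On $Q$, the map $\Phi=T_{h^\sharp}^M$ is therefore
\[\Phi=T^M\circ(T^{-q}\circ S\circ T^q)\circ S .\]
Estimate \eqref{e:kick} applies with a uniform constant, because $r\ge k+4$. Together with (i), (iv) and \eqref{e:id}, it gives
\[\Phi=\id+\cX_{W+W\circ T^q}+O(e^{-N+o(N)})\quad\text{in }C^k,\]
in the coordinates $(x,y)$. By (i) and \eqref{e:Q}, we have in $C^{k+1}$
\[W+W\circ T^q=t\,\omega_0\Delta\bigl[(1+O(s^{-5}))\,v_0(x)+(1+O(s^{-5}))\,v_1(y)\bigr]+O(e^{-N}).\]

Now fix $\sigma$ and use the coordinates $(x,\hat y)\in[-2,2]\times[-5,5]$, where $y=y_\sigma+\Delta\hat y$. This rescaling multiplies the exponentially small errors by $e^{o(N)}$. The bracket above becomes $H_\sigma+O(s^{-5})$ in $C^{k+1}$, and $\omega=\omega_0\Delta(1+O(s^{-5}))\,dx\wedge d\hat y$. Thus, uniformly in $\sigma$ and $a$,
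\begin{equation}\label{e:Phi}
\Phi=\id+t\,(-\partial_{\hat y}H_\sigma,\ \partial_xH_\sigma)+O(ts^{-5})\quad\text{in }C^k .
\end{equation}
We also record that, on $Q$,
\begin{equation}\label{e:imp}
(\Psi_{h^\sharp}-\psi^0)/\nu=x+O(s^{-2}).
\end{equation}

\medskip
\noindent\textbf{Fourth step: Invariant annuli and their statistics.}
In the coordinates $(\Theta,R)$, formula \eqref{e:Phi} becomes $\Phi=(\Theta+t\Omega_\sigma(R),R)+O(ts^{-5})$. Set $R=1+s^{-2}\rho$ with $|\rho|\le3$, and $\gamma=ts^{-2}\Omega'_\sigma(1)$. Then, in $C^k$,
\[\Phi(\Theta,\rho)=\bigl(\Theta-\tfrac43t+\gamma(\rho+O(s^{-1})),\ \rho+\gamma\,O(s^{-1})\bigr).\]
An essential simple closed curve in this annulus and its image bound discs in the $(x,\hat y)$-plane. These discs contain the origin and have the same $\omega$-area, so the two curves meet. By Theorem \ref{t:twist}, there are invariant curves in $\{1\le\rho\le2\}$ and in $\{-2\le\rho\le-1\}$. They bound a $\Phi$-invariant annulus $\mathcal A_\sigma$, which contains $\{|\rho|\le1\}$. The annuli of different words lie in disjoint strips. Viewed in $\A$, each has measure at least
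\begin{equation}\label{e:meas}
\mathrm{const}\cdot|\omega_0|\,\Delta\,s^{-2}\ge\mathrm{const}\cdot2^{-n}s^{-15}.
\end{equation}

Along any $\Phi$-orbit in $\mathcal A_\sigma$, we have $R=1+O(s^{-2})$, and $\Theta$ changes by $-\frac43t(1+O(s^{-2}))$ at each step. Compare the sum of $\phi_i(x)$ over each full turn with its integral in $\Theta$. This shows that every limit value of the Birkhoff averages of $\phi_i(x)$ under $\Phi$ is $m_i(\sigma)+O(ns^{-2})$.

Define a function on $\A$ by $\tilde\phi_i(\psi,\delta)=\phi_i((\psi-\psi^0)/\nu)$ for $\psi\in J_0$, and by zero elsewhere. Its Lipschitz constant is $O(nq^2s^6)$. By $(\ast)$ and \eqref{e:imp}, the empirical measure $\mathsf e$ of a point of $\mathcal A_\sigma$ satisfies
\[\int\tilde\phi_i\,d\mathsf e=\frac1M\bigl(m_i(\sigma)+O(ns^{-2})\bigr).\]
Let $\mathsf e'$ be the empirical measure of a point of $\mathcal A_{\sigma'}$ with $\sigma'\ne\sigma$, and choose $i$ such that $\sigma_i\ne\sigma_i'$. Since $n^2=o(s)$, the error $O(ns^{-2})$ is negligible compared with the gap $1/(6\pi ns)$ in \eqref{e:avg}. As $n^2q^3=o(s)$, we obtain for large $q$
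\begin{equation}\label{e:sep}
\mathsf d(\mathsf e,\mathsf e')\ge\frac{\mathrm{const}}{sq\cdot ns\cdot nq^2s^6}\ge s^{-9}.
\end{equation}

\medskip
\noindent\textbf{Conclusion.}
Let $\eps=s^{-25}$ and $\kappa=1/(26(k+3))$, so that $\eps^{-\kappa}=o(n)$. By \eqref{e:meas}, \eqref{e:sep} and Lemma \ref{l:count}, for all large $q$ and all $a\in K$,
\[\cE_{h^\sharp_a}(\eps)>2^{n-1}>\exp(\eps^{-\kappa}).\]

It remains to see that this bound persists. Apart from the invariance of $\omega$ and a bound on the total area, the fourth step used only $(\ast)$, \eqref{e:Phi} and \eqref{e:imp}. Take $q$ so large that $\eps<1/j$ and that the argument still applies when the constants in these estimates are doubled. Fix $a$, and keep the set $Q$, its coordinates and the functions $\tilde\phi_i$. The three properties involve finitely many iterates and derivatives on a compact set. They therefore hold, with doubled constants, for every table close enough to $h_a^\sharp$.

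Hence $h_a^\sharp\in\cO_j$ for every $a\in K$. Since $h^\sharp\to h$ in $C^r(K\times\T)$ and $r$ is arbitrarily large, Theorem \ref{C} is proved. \qed

\end{document}
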